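\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[english]{babel}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Za}{\mathbb Z}
\newcommand{\Ra}{\mathbb R}
\newcommand{\Ta}{\mathbb T}
\newcommand{\Hi}{\mathcal H}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\Oh}{{\mathcal O}(\hbar^\infty)}
\newcommand{\scal}[1]{\langle #1 \rangle}
\newcommand{\finpreuve}{\hfill $\Box$ \medskip}

\begin{document}

\title{{\bf \sc Revivals and almost complete scarring for perturbed quantized hyperbolic toral automorphisms}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $d\geq 3$ we construct smooth Anosov symplectomorphisms of the $2d$-torus whose quantizations have eigenfunctions that put, in the classical limit, a fraction of their mass arbitrarily close to $1$ on a single hyperbolic fixed point. The bound $1/2$ that holds for linear maps of the two-torus therefore has no analogue for general Anosov maps. On the four-torus we also obtain strong scars for explicit nonlinear perturbations which are real analytic and arbitrarily small. The main tool is a revival of squeezed states, which survives a nonlinear slowing down of the dynamics.
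\end{abstract}

\section{Introduction}

By Schnirelman's theorem, most eigenfunctions of a quantum system with ergodic classical limit equidistribute in phase space (see \cite{BoDB} for maps of the torus). The quantum unique ergodicity conjecture \cite{RS} asserts that in negative curvature there are no exceptions. The most drastic kind of exception is a {\it strong scar}, that is a limit measure giving positive mass to a periodic orbit. Strong scars do occur for the quantized linear hyperbolic automorphisms of $\Ta^2$ \cite{FNDB}. They can carry one half of the mass, and no more \cite{BonDB,FN}.

Both facts were proven by using linearity. Bouclet and De Bi\`evre \cite{BDB} took up the problem of controlling scars for nonlinear perturbations of these maps. They showed that eigenfunctions cannot concentrate completely and rapidly on periodic orbits. Complete concentration was later ruled out for Anosov geodesic flows by Anantharaman \cite{An}. Lower bounds on the entropy of the limit measures followed \cite{AN,Ri}, including one for nonlinear Anosov maps \cite{No}. When all expansion rates are equal, these bounds again limit the weight of a scar to $1/2$. They become weaker when the rates vary. This leaves two questions. Can a genuinely nonlinear Anosov map have strong scars at all? If so, is their weight at most $1/2$, or at most some universal constant smaller than $1$?

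In this paper we show that the first answer is yes and the second is no. Our main result (Theorem \ref{main}) implies the following. For every $d\geq3$ and every $\eta>0$, there is a smooth Anosov symplectomorphism $\Phi$ of $\Ta^{2d}$, with a fixed point $x_*$, whose quantization has a sequence of exact normalized eigenfunctions $\psi_\hbar$ such that
\begin{equation}\label{result}
\scal{\psi_\hbar,\Op(f)\psi_\hbar}\rightarrow\int_{\Ta^{2d}} f\,d\mu\quad\mbox{for all } f\in C^\infty(\Ta^{2d}),
\qquad \mu(\{x_*\})\geq 1-\eta .
\end{equation}
The map $\Phi$ is a linear automorphism $A$ followed by finitely many Hamiltonian kicks, which do not depend on $\hbar$ and are quantized by the usual Weyl rule. It is topologically conjugate to $A$, and $A$ does not depend on $\eta$. In particular the entropy of a limit measure can be an arbitrarily small fraction of the topological entropy (Corollary \ref{entropy}).

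The proof has three steps. For suitable $\hbar$, the linear quantum dynamics has a period of order $|\ln\hbar|$. We take for $A$ a product of maps of $\Ta^2$ and follow a product of squeezed states whose factors are out of step. During a fixed fraction of the period, all the factors are localized and the state passes close to $x_*$. At every other time, at least one factor is localized away from the corresponding coordinate of $x_*$. A perturbation supported near $x_*$ is therefore felt only during the passage. In the second step we construct such a perturbation. It makes the passage $m$ times longer, leaves its outcome unchanged up to $\Oh$, and preserves the Anosov property. The state still revives (Proposition \ref{revival}), but it now spends a fraction $m/(m+19)$ of its cycle near $x_*$. In the last step we pass from this approximate revival to exact eigenfunctions, by following the eigenvalues as a parameter varies and using Baire's theorem.

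These maps are not $C^1$-close to $A$ when $m$ is large. We therefore also consider the perturbative and analytic setting of \cite{BDB}. On $\Ta^4$, we show that a family of nonlinear maps introduced by Kelmer \cite{Ke1,Ke2} has strong scars whenever the potential is a trigonometric polynomial, for every value of the coupling constant (Theorem \ref{analytic}). For odd potentials the quantum period is again logarithmic, and any periodic orbit carries a scar of weight at least $1/4$.

The scope of these results should be kept in mind. They concern special maps and special sequences of values of $\hbar$. They say nothing about Laplacians, nor about maps of $\Ta^2$. The method for \eqref{result} needs a region of phase space that the state avoids most of the time, and in the lowest dimension the full support theorems \cite{DJN,Sch} stand in its way.

To our knowledge, the closest earlier results are the following. Kelmer \cite{Ke1} found scars for nonlinear Anosov maps on invariant coisotropic tori, which have at least half the dimension of phase space and carry no atoms. Gutkin \cite{Gu} constructed eigenstates that saturate an entropy bound for piecewise linear interval maps with varying slopes. Strong scars are also known for logarithmic quasimodes \cite{EN}. Several of our ingredients are borrowed. The use of short periods comes from \cite{FNDB}. For the idea that eigenfunctions of a reducible automorphism can avoid an open set, and that its factors may be put out of step for this purpose, we are indebted to the examples in \cite{Ke1,DyJe}. Slowing down a toral automorphism near a fixed point goes back to Katok \cite{Kat}. The variation of eigenvalues is in the spirit of Hassell's work on the stadium \cite{Ha}.

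\section{Weyl quantization and squeezed states}

We first fix notation; see \cite{BoDB,BDB} for the torus and \cite{Zw} for the symbol calculus. Throughout, $2\pi\hbar N=1$ with $N$ a positive integer. On $L^2(\Ra^d)$ we write $\Op(f)$ for the Weyl quantization of $f$, $T(x)$ for the phase space translation by $x\in\Ra^{2d}$, and $M(R)$ for a metaplectic quantization of $R\in Sp(d,\Ra)$. The latter is defined up to a phase and satisfies $M(R)^{-1}\Op(f)M(R)=\Op(f\circ R)$.

The Hilbert space of the torus, with trivial Bloch angles, is $\Hi_N=\ell^2((N^{-1}\Za/\Za)^d)$. It is the range of the periodization map
$$
(S\varphi)(q)=N^{-d/2}\sum_{k\in\Za^d}\varphi(q+k),\qquad \varphi\in{\mathcal S}(\Ra^d).
$$
For $n\in\Za^{2d}$ one has $ST(n)=\pm S$, and Poisson summation gives
\begin{equation}\label{norm}
\|S\varphi\|^2=\|\varphi\|_{L^2}^2+\sum_{n\in\Za^{2d}\setminus\{0\}}\pm\scal{\varphi,T(n)\varphi}.
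\end{equation}
The following operators pass through $S$ and define operators on $\Hi_N$, which we denote by the same symbols: $\Op(f)$ for $f\in C^\infty(\Ta^{2d})$; $T(k/N)$ for $k\in\Za^{2d}$; and $M(A)$ for $A\in Sp(d,\Za)$ with $A\equiv I \bmod 2$. The last two kinds are unitary. The $T(k/N)$ act irreducibly on $\Hi_N$ and depend only on $k \bmod 2N$. All these constructions are compatible with the decomposition $\Ta^{2d}=(\Ta^2)^d$, under which $\Hi_N$ is a tensor product.

For real $g\in C^\infty(\Ta^{2d})$, we write $\phi_g$ for the time one map of its Hamiltonian flow. It is quantized by $e^{-i\Op(g)/\hbar}$. A {\it semiclassical measure} of a quantum map is a limit $\mu$, in the sense of \eqref{result}, of normalized eigenfunctions along some sequence $N\to\infty$. It is a probability measure, invariant under the classical map.

A {\it squeezed state} with center $x\in\Ra^{2d}$ and matrix $R\in Sp(d,\Ra)$ is a state equal, up to a phase, to
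$$
T(x)M(R)\eta_\hbar,\qquad \eta_\hbar(q)=(\pi\hbar)^{-d/4}e^{-q^2/2\hbar}.
$$
We call it {\it narrow} if $\|R\|\leq\hbar^{-9/20}$. If $Q$ is a real polynomial of degree at most two, $e^{-it\Op(Q)/\hbar}$ maps squeezed states to squeezed states. The center follows the flow of $Q$, and the matrix is multiplied on the left by the differential of this flow.

\begin{lemm}\label{small}
Let $\varphi$ be a narrow squeezed state whose center $x$ lies in a fixed bounded set, and fix $r>0$. Then $\|S\varphi\|=1+\Oh$. If $f\in C^\infty(\Ra^{2d})$ vanishes on the ball $B(x,r)$ and $|\partial^\gamma f(y)|\leq C_\gamma\scal{y}^2$ for all $\gamma$, then
$$
\|S\,\Op(f)\varphi\|=\Oh .
$$
For each power of $\hbar$, the implied constant is bounded linearly by finitely many of the $C_\gamma$.
\end{lemm}

\noindent{\it Proof.} We have $|\scal{\varphi,T(n)\varphi}|=e^{-|R^{-1}n|^2/4\hbar}$ and $|R^{-1}n|\geq\hbar^{9/20}|n|$, so the first statement follows from \eqref{norm}.

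Let $D_\hbar$ be the unitary dilation with $D_\hbar\eta_1=\eta_\hbar$, and let $\Op_1$ be the Weyl quantization for $\hbar=1$. Up to a phase,
$$
\Op(f)\varphi=T(x)M(R)D_\hbar\,\Op_1(\tilde f)\eta_1,\qquad \tilde f(y)=f(x+\sqrt\hbar Ry).
$$
Since $\|\sqrt\hbar R\|\leq\hbar^{1/20}$, the symbol $\tilde f$ obeys bounds of the same form as $f$, and it vanishes for $|y|\leq r\hbar^{-1/20}$. For every $k$ we thus have $|\partial^\gamma\tilde f(y)|\leq C_{\gamma,k}\hbar^k\scal{y}^{2+20k}$. Hence $\Op_1(\tilde f)\eta_1=\Oh$ in every Schwartz seminorm. Conjugation by $T(x)M(R)D_\hbar$ turns $q$ and $\partial_q$ into affine combinations of these operators, with coefficients bounded by powers of $\hbar^{-1}$. So this operator loses only a power of $\hbar$ on each Schwartz seminorm, and the same is true of $S$. \finpreuve

We shall use this lemma through the two consequences below. In both, $g\in C^\infty(\Ta^{2d})$ is real, $r>0$ is fixed, and the estimates are uniform for $g$ in a bounded set.

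\begin{lemm}\label{quadratic}
Let $Q$ be a real polynomial of degree at most two, with bounded coefficients. Assume that the states $\varphi_s=e^{-is\Op(Q)/\hbar}\varphi_0$, $0\leq s\leq1$, are narrow squeezed states with bounded centers $x_s$, and that $g=Q$ on each ball $B(x_s,r)$. Then
$$
e^{-i\Op(g)/\hbar}S\varphi_0=S\varphi_1+\Oh .
$$
\end{lemm}

\noindent{\it Proof.} The derivative of $e^{is\Op(g)/\hbar}S\varphi_s$ has norm $\hbar^{-1}\|S\,\Op(g-Q)\varphi_s\|=\Oh$. \finpreuve

\begin{lemm}\label{guard}
Write the points of $\Ta^{2d}$ as $(x_1,\dots,x_d)$ with $x_i\in\Ta^2$. Let $\psi=\psi_1\otimes\dots\otimes\psi_d$ have bounded factors. Assume that, for one index $i$, $\psi_i=S\varphi$ with $\varphi$ a narrow squeezed state of center $c$, and that $g$ vanishes on $\{\mathrm{dist}(x_i,c)<r\}$. Then
$$
e^{-i\Op(g)/\hbar}\psi=\psi+\Oh .
$$
\end{lemm}

\noindent{\it Proof.} As $ST(n)=\pm S$, we may take $c\in[0,1)^2$. Expand $g$ in a Fourier series in the variables other than $x_i$. This gives $\Op(g)=\sum_k\Op(g_k)\otimes T_k$, with $T_k$ unitary. The functions $g_k(x_i)$ vanish on $B(c,r)$, and their derivatives decay rapidly in $k$. By Lemma \ref{small}, $\Op(g)\psi=\Oh$. Finally $\|e^{-i\Op(g)/\hbar}\psi-\psi\|\leq\hbar^{-1}\|\Op(g)\psi\|$. \finpreuve

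\section{Slowing down a quantized hyperbolic map}

In this section we define the maps and state the main theorem. Let
$$
A_0=\begin{pmatrix}1&4\\4&17\end{pmatrix},\qquad \Lambda=9+4\sqrt5 .
$$
The matrix $A_0$ is symmetric, has eigenvalues $\Lambda^{\pm1}$, and is congruent to $I$ modulo $4$. For $d\geq3$ we consider the automorphism of $(\Ta^2)^d$ given by
$$
A=A_0\oplus A_0\oplus A_0^2\oplus\dots\oplus A_0^2 .
$$
Its real powers $A^t$ form the Hamiltonian flow of a quadratic form $H$ on $\Ra^{2d}$, and $\|A^t\|=\Lambda^{2|t|}$. The point $a=(1/4,0)\in\Ta^2$ is fixed by $A_0$, so $x_*=(a,\dots,a)$ is fixed by $A$.

Write $a=a_u+a_s$, where $A_0a_u=\Lambda a_u$ and $A_0a_s=\Lambda^{-1}a_s$. These vectors are orthogonal and nonzero. For $t\in\Za$ we have, modulo $\Za^2$,
\begin{equation}\label{hetero}
A_0^ta_u=\Lambda^ta_u\equiv a-\Lambda^{-t}a_s,\qquad A_0^ta_s=\Lambda^{-t}a_s\equiv a-\Lambda^{t}a_u .
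\end{equation}
Thus the orbit of $a_u$ goes from $0$ to $a$, and the orbit of $a_s$ goes from $a$ to $0$. Let $O$ be the closure in $\Ta^2$ of the set
$$
\{A_0^{-t}a_u,\ A_0^ta_s\ :\ t\in\Za,\ t\geq0\}\ \cup\ \{-A_0^ta_u,\ -A_0^ta_s\ :\ t\in\Za\}.
$$
By \eqref{hetero}, $O$ is countable and contains $-a$. Each of its points has a representative $\pm\theta a_u$, $\pm\theta a_s$, $-a+\theta a_u$ or $-a+\theta a_s$, with $0\leq\theta\leq1$. These representatives lie in the disc of radius $1/4$ about the origin and differ from $a$, so $a\notin O$. Consequently
$$
\Sigma=\{x\in\Ta^{2d}\ :\ x_i\in O\mbox{ for some }i\in\{1,2,3\}\}
$$
is a compact set of measure zero which does not contain $x_*$. Our states will approach and leave $x_*$ along the vectors
$$
v_-=(-a_s,0,0,\dots,0),\qquad v_+=(0,-a_u,0,\dots,0),\qquad A^tv_\pm=\Lambda^{\pm t}v_\pm .
$$

Now fix an integer $m\geq1$, and a real function $\chi\in C_0^\infty(\Ra^{2d})$ such that
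\begin{align}
\chi=1&\ \mbox{ near }\ \{\theta v_-:0\leq\theta\leq\Lambda^{-1/m}\}\cup\{\theta v_+:0\leq\theta\leq\Lambda^{1/(2m)}\},\label{chi1}\\
\chi=0&\ \mbox{ near }\ \{\theta v_-:\theta\geq1\}\cup\{\theta v_+:\theta\geq\Lambda^{1/m}\}.\label{chi0}
\end{align}
Let $K$ be a large multiple of $2m$, and then $\ell$ a large multiple of $K!$. Set
$$
L=K-K/m,\qquad \tau_k=1-k/K\quad(0\leq k\leq L),
$$
so that $\tau_0=1$, $\tau_L=1/m$, and $\ell\in\tau_k\Za$ for all $k$. The kicks are
\begin{equation}\label{kicks}
g_k(x_*+y)=-K^{-1}\chi(\Lambda^{k\ell}y)H(y),\qquad 1\leq k\leq L .
\end{equation}
We take $\ell$ so large that they are supported in a closed ball about $x_*$, of radius less than $1/4$ and disjoint from $\Sigma$, and we extend them periodically. Near $x_*$, each kick undoes a fraction $1/K$ of one step of $A$.

Define a discrete subset of $[0,\infty)$ and a compact subset of $\Ta^{2d}$ by
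$$
{\mathcal T}=\bigcup_{k=0}^{L-1}\big([k\ell,(k+1)\ell]\cap\tau_k\Za\big)\ \cup\ \big([L\ell,\infty)\cap m^{-1}\Za\big),
\qquad Z=\{x_*\}\cup\{x_*+\Lambda^{-s}v_\pm : s\in{\mathcal T}\}.
$$
The only accumulation point of $Z$ is $x_*$. Let $X_0$ be the space of real $b\in C^\infty(\Ta^{2d})$ such that $b=0$ near $\Sigma$ and $db=0$ near $Z$. Let $X$ be its closure in $C^\infty(\Ta^{2d})$. This Fr\'echet space contains every real smooth function whose support avoids the closed null set $\Sigma\cup Z$. For $b\in X$, the classical and quantum maps are
\begin{align*}
\Phi_b&=\phi_b\circ\phi_{g_L}\circ\dots\circ\phi_{g_1}\circ A,\\
U_b&=e^{-i\Op(b)/\hbar}\,e^{-i\Op(g_L)/\hbar}\cdots e^{-i\Op(g_1)/\hbar}\,M(A).
\end{align*}

\begin{prop}\label{anosov}
If $K$ and then $\ell$ are large enough, the following holds for all $b$ in a neighborhood of $0$ in $X$. The map $\Phi_b$ is Anosov and topologically conjugate to $A$. It fixes $x_*$, and $D\Phi_b(x_*)=A^{1/m}$.
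\end{prop}

The proof is given in Appendix \ref{appanosov}, and we fix such $K$ and $\ell$ from now on. For $m\geq2$, the eigenvalues at $x_*$ show that $\Phi_b$ is not $C^1$-conjugate to a linear map. Since $\mathrm{tr}\,A_0^n$ is even, the numbers
$$
N_\nu=\tfrac12\big(\Lambda^{60\nu}+\Lambda^{-60\nu}\big),\qquad \nu\geq1,
$$
are integers. We can now state our main result.

\begin{theo}\label{main}
Let $d\geq3$ and $m\geq1$. For every $b$ in a dense $G_\delta$ subset of $X$, the quantum map $U_b$ has, along a subsequence of $(N_\nu)$, a semiclassical measure $\mu$ with
$$
\mu(\{x_*\})\geq\frac{m}{m+19}.
$$
\end{theo}

Taking $m$ large and $b$ small in this set gives \eqref{result}. The weight exceeds $1/2$ as soon as $m\geq20$. For $m=1$ there are no kicks $g_k$, and we get strong scars for perturbations $e^{-i\Op(b)/\hbar}M(A)$ with $b$ arbitrarily small in $C^\infty$. Since the Kolmogorov--Sinai entropy is affine and bounded by the topological entropy, we also obtain the following.

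\begin{coro}\label{entropy}
For every $d\geq3$ and $\eta>0$, there is a smooth Anosov symplectomorphism $\Phi$ of $\Ta^{2d}$, topologically conjugate to $A$, whose quantization has a semiclassical measure $\mu$ with $h_{KS}(\mu)\leq\eta\,h_{top}(\Phi)$.
\end{coro}

\noindent{\it Remark.} It is instructive to compare with the bound $h_{KS}(\mu)\geq\frac12\int\ln J^u\,d\mu$, conjectured in \cite{An,AN} for geodesic flows, where $J^u$ is the unstable Jacobian. Suppose that it holds for $\Phi_b$, and write $\mu=w\delta_{x_*}+(1-w)\mu'$ and $\Gamma=h_{top}(A)$. We have $\ln J^u(x_*)=\Gamma/m$. Ruelle's inequality for $\mu'$ then gives $w\Gamma/m\leq(1-w)h_{KS}(\mu')\leq(1-w)\Gamma$, that is $w\leq m/(m+1)$. Theorem \ref{main} thus reaches the order of magnitude of $1-w$ allowed by that bound.

\section{Revivals and strong scars}

\subsection{The revival of a squeezed state}

In this section $N=N_\nu$ with $\nu$ large, and we set $J=12\nu$. Constants may depend on $d,m,K,\ell$ and on the functions involved, but not on $\nu$. Note that $\Lambda^{27\nu}\leq\hbar^{-9/20}$.

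By the Cayley--Hamilton theorem, $A_0^{120\nu}=-I+2NA_0^{60\nu}\equiv-I \bmod 2N$. So $M(A_0)^{120\nu}$ and $M(-I)$ act in the same way, by conjugation, on all the $T(k/N)$. By Schur's lemma,
\begin{equation}\label{parity}
M(A_0)^{120\nu}=M(-I)\quad\mbox{up to a phase}
\end{equation}
on the Hilbert space of $\Ta^2$. In particular $M(A)^{240\nu}=e^{i\gamma}I$ on $\Hi_N$, for some real $\gamma$.

Let $H_*(x)=H(x-x_*)$. We consider the solution $\varphi(t)=e^{-it\Op(H_*)/\hbar}\varphi(0)$, $t\in\Ra$, which consists of squeezed states with centers and matrices
\begin{align*}
c(t)&=x_*+\Lambda^{-t}v_-+\Lambda^{t-J}v_+,\\
R(t)&=A_0^{t+14\nu}\oplus A_0^{t-26\nu}\oplus A_0^{2(t-6\nu)}\oplus\dots\oplus A_0^{2(t-6\nu)} .
\end{align*}
These states are narrow for $-1\leq t\leq J+1$. Set $\Psi(t)=S\varphi(t)$. By Lemma \ref{small} and \eqref{translate} below, $\|\Psi(t)\|=1+\Oh$ for all integers $t$. Up to a phase, $e^{-i\Op(H_*)/\hbar}$ equals $T(x_*-Ax_*)M(A)$, and $x_*-Ax_*\in\Za^{2d}$. We can therefore choose the phase of $M(A)$, which has no effect on eigenfunctions, so that
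\begin{equation}\label{translate}
M(A)\Psi(t)=\Psi(t+1),\qquad t\in\Ra .
\end{equation}

We first show that the perturbation is not felt outside the time interval $[0,J]$.

\begin{lemm}\label{outside}
Let $b\in X_0$. Uniformly for integers $t$ with $J<t\leq240\nu$,
$$
U_b\Psi(t-1)=\Psi(t)+\Oh .
$$
\end{lemm}

\noindent{\it Proof.} For integer $t$, the state $\Psi(t)=M(A)^t\Psi(0)$ is a tensor product $\psi_1(t)\otimes\dots\otimes\psi_d(t)$, with factors of norm $1+\Oh$. By \eqref{hetero}, the centers of the first three factors at $t=0$ are $a_u$, $A_0^{-J}a_s$ and $a$, modulo $\Za^2$. By \eqref{parity}, for every $k\in\Za$ each of the following states is the periodization of a narrow squeezed state:
$$
\begin{array}{lll}
\psi_1(t+120\nu k),&\mbox{with center }(-1)^kA_0^ta_u,&\mbox{if }-41\nu\leq t\leq13\nu;\\[2pt]
\psi_2(t+120\nu k),&\mbox{with center }(-1)^kA_0^{t-J}a_s,&\mbox{if }-\nu\leq t\leq53\nu;\\[2pt]
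\psi_3(t+60\nu k),&\mbox{with center }(-1)^ka,&\mbox{if }-7\nu\leq t\leq19\nu.
\end{array}
$$
Indeed, in these ranges the corresponding block of $R(t)$ has norm at most $\Lambda^{27\nu}$. We deduce that at each time between $J$ and $240\nu$ one factor is narrow, as follows:
$$
\begin{array}{c|c|c}
t/\nu&\mbox{factor}&\mbox{center}\\ \hline
{[12,53]}&2&A_0^{t-J}a_s\\
{[53,79]}&3&-a\\
{[79,133]}&1&-A_0^{t-120\nu}a_u\\
{[133,173]}&2&-A_0^{t-120\nu-J}a_s\\
{[173,199]}&3&-a\\
{[199,240]}&1&A_0^{t-240\nu}a_u
\end{array}
$$
Every center in this table belongs to $O$. The functions $g_1,\dots,g_L,b$ vanish on a fixed neighborhood of $\Sigma$. By Lemma \ref{guard}, each of the corresponding kicks leaves $\Psi(t)=M(A)\Psi(t-1)$ unchanged up to $\Oh$. \finpreuve

During the interval $[0,J]$, the perturbed dynamics runs through the same states $\Psi(t)$, but in smaller steps. For $J/2>L\ell$, let
$$
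{\mathcal T}_J=\{s,\ J-s\ :\ s\in{\mathcal T},\ s\leq J/2\}.
$$
This set contains $0$, $J/2$ and $J$, and it has $mJ+{\mathcal O}(1)$ elements.

\begin{lemm}\label{inside}
Let $b\in X_0$. Uniformly for consecutive elements $t<t'$ of ${\mathcal T}_J$,
$$
U_b\Psi(t)=e^{-ib(c(t'))/\hbar}\,\Psi(t')+\Oh .
$$
\end{lemm}

\noindent{\it Proof.} By Lemma \ref{quadratic}, the kick $e^{-i\Op(g_i)/\hbar}$ acts as follows on $\Psi(s)$, $0\leq s\leq J+1$, up to $\Oh$. It gives $\Psi(s-1/K)$ if $g_i=-H_*/K$ on a neighborhood of fixed size of the arc $c([s-1/K,s])$. It gives $\Psi(s)$ if $g_i=0$ on a neighborhood of fixed size of $c(s)$.

We shall define an integer $k\in[0,L]$ with $t'=t+\tau_k$, and check two facts:
\begin{itemize}
\item[(a)] for $1\leq i\leq k$, $g_i=-H_*/K$ near $c(t+\tau)$ for all $\tau\in[\tau_i,\tau_{i-1}]$;
\item[(b)] for $k<i\leq L$, $g_i=0$ near $c(t')$.
\end{itemize}
It then follows that the first $k$ kicks take $M(A)\Psi(t)=\Psi(t+\tau_0)$ successively to $\Psi(t+\tau_1),\dots,\Psi(t+\tau_k)$, and that the remaining ones do nothing.

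Suppose first that $t<J/2$. Let $k$ be the largest integer in $[0,L]$ with $k\ell\leq t$. Then $t'=t+\tau_k$, and $t'\leq(k+1)\ell$ if $k<L$. For $0\leq\tau\leq1$ we have
$$
\Lambda^{i\ell}\big(c(t+\tau)-x_*\big)=\Lambda^{i\ell-t-\tau}v_-+o(1)\qquad\mbox{as }\nu\to\infty .
$$
In case (a) the exponent is at most $-\tau_k\leq-1/m$, and \eqref{chi1} applies. In case (b) it equals $i\ell-t'\geq0$, and \eqref{chi0} applies.

Suppose now that $t\geq J/2$, and put $s=J-t>0$. Let $k$ be the largest integer in $[0,L]$ with $k\ell<s$. Then $t'=t+\tau_k$ and $s\geq k\ell+\tau_k$, while $s\leq(k+1)\ell$ if $k<L$. This time
$$
\Lambda^{i\ell}\big(c(t+\tau)-x_*\big)=\Lambda^{i\ell-s+\tau}v_++o(1).
$$
In case (a) the exponent is at most $\tau_{k-1}-\tau_k=1/K\leq1/(2m)$ if $i=k$, and at most $1-\ell\leq0$ if $i<k$. So \eqref{chi1} applies. In case (b) it is at least $\tau_k\geq1/m$, and \eqref{chi0} applies. All the neighborhoods have a size independent of $\nu$, because $\chi$, $L$ and $\ell$ are fixed.

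Finally, $c(t')$ is at distance $o(1)$ from $Z$, and $db=0$ on a fixed neighborhood of $Z$. Hence $b$ is constant on a ball of fixed radius about $c(t')$. Lemma \ref{quadratic}, with $Q$ constant, gives the phase factor. \finpreuve

The two lemmas describe a full cycle. Its length is
$$
P=(240\nu-J)+\#{\mathcal T}_J-1=(228+12m)\nu+{\mathcal O}(1).
$$
Since $P={\mathcal O}(|\ln\hbar|)$, the errors add up to $\Oh$, and we obtain the following.

\begin{prop}\label{revival}
For $b\in X_0$, set ${\mathcal A}(b)=\sum_{t\in{\mathcal T}_J\setminus\{0\}}b(c(t))$. Then
$$
U_b^P\,\Psi(0)=e^{i\gamma-i{\mathcal A}(b)/\hbar}\,\Psi(0)+\Oh .
$$
The estimate is uniform when $b$ ranges over a bounded segment in $X_0$.
\end{prop}

If $\zeta\in X_0$ equals $1$ near $x_*$, then $\zeta(c(t))=1$ for all but ${\mathcal O}(1)$ elements $t$ of ${\mathcal T}_J$. Therefore
\begin{equation}\label{weight}
\frac{{\mathcal A}(\zeta)}{P}\rightarrow\frac{12m}{228+12m}=\frac{m}{m+19}=:w,\qquad\nu\to\infty .
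\end{equation}

\subsection{From the revival to eigenstates}

An approximate revival does not by itself locate any eigenfunction, since many eigenvalues may be extremely close to one another. However, Proposition \ref{revival} holds along a whole segment of perturbations, and it tells us how fast the approximate eigenvalue moves. The next lemma shows that some true eigenvalue must move at least as fast.

\begin{lemm}\label{speed}
Let $U(\theta)$, for $\theta$ in a compact interval $I$, be a real analytic family of unitary operators on a space of dimension $D$. Set $C(\theta)=iU'(\theta)U(\theta)^{-1}$. Let $P\geq1$ be an integer, and let $\alpha,\gamma\in\Ra$. Assume that $|\alpha|\leq B$ and $\|C(\theta)\|\leq B$. Assume also that, for every $\theta\in I$, some eigenphase of $U(\theta)^P$ is within $\delta<\pi$ of $\gamma-P\alpha\theta$, modulo $2\pi$. If $\varepsilon>0$ satisfies
\begin{equation}\label{smalldelta}
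2D\delta\,(B|I|+2)<\varepsilon|I|,
\end{equation}
then there exist $\theta\in I$ and an eigenspace $E$ of $U(\theta)$ such that $\scal{v,C(\theta)v}>\alpha-\varepsilon$ for all unit vectors $v\in E$.
\end{lemm}

\noindent{\it Proof.} By Rellich's theorem \cite[Chapter II]{Ka}, $U(\theta)$ has an analytic orthonormal basis of eigenvectors, with analytic eigenphases $\sigma_1(\theta),\dots,\sigma_D(\theta)$. Outside a finite subset of $I$, two eigenvalues are equal only if they are equal identically. For such $\theta$, differentiating the eigenvalue equation shows that the compression of $C(\theta)$ to the whole eigenspace of $e^{i\sigma_j(\theta)}$ is the scalar $-\sigma_j'(\theta)$.

If the conclusion fails, it follows that $-\sigma_j'\leq\alpha-\varepsilon$ on $I$, for all $j$. The functions $f_j(\theta)=P\sigma_j(\theta)+P\alpha\theta-\gamma$ then satisfy
$$
P\varepsilon\leq f_j'\leq2PB .
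$$
The range of $f_j$ meets at most $PB|I|+2$ of the intervals $[2\pi k-\delta,2\pi k+\delta]$, $k\in\Za$. The preimage of each of them has length at most $2\delta/(P\varepsilon)$. By assumption these preimages, taken over all $j$ and $k$, cover $I$. Hence $|I|\leq2D\delta(B|I|+2)/\varepsilon$, which contradicts \eqref{smalldelta}. \finpreuve

\noindent{\bf Proof of Theorem \ref{main}.} Choose smooth functions $0\leq\zeta_l\leq1$, $l\geq1$, equal to $1$ near $x_*$ and supported in $B(x_*,1/l)$. Consider the set of $b\in X$ for which there exist $\nu\geq l$ and a unit eigenvector $v\in\Hi_{N_\nu}$ of $U_b$ with
\begin{equation}\label{good}
\scal{v,\Op(\zeta_i)v}>w-1/l,\qquad i=1,\dots,l .
\end{equation}
Let $G_l$ be the interior of this set in $X$. If $b\in\bigcap_lG_l$, we pick one such eigenvector for each $l$ and extract a subsequence that converges to a semiclassical measure $\mu$. Then $\int\zeta_i\,d\mu\geq w$ for all $i$, and so $\mu(\{x_*\})\geq w$. By Baire's theorem, it only remains to show that each $G_l$ is dense in $X$.

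Fix $l$, $b\in X_0$ and $\theta_0>0$. Choose a ball about $x_*$, disjoint from $\Sigma$, on which $b$ is constant and $\zeta_1=\dots=\zeta_l=1$. Let $0\leq\zeta\leq1$ be compactly supported in this ball and equal to $1$ near $x_*$, with $d\zeta$ supported in a spherical shell that avoids $Z$. Such a shell exists because $Z$ accumulates only at $x_*$. Then $\zeta\in X_0$.

We apply Lemma \ref{speed} to $U(\theta)=U_{b+\theta\zeta}$ on $\Hi_{N_\nu}$, with $I=[0,\theta_0]$. Here
$$
C(\theta)=\frac1\hbar\int_0^1e^{-is\Op(b+\theta\zeta)/\hbar}\,\Op(\zeta)\,e^{is\Op(b+\theta\zeta)/\hbar}\,ds=\frac1\hbar\Op(\zeta)+\Oh .
$$
The last equality holds because $b$ is constant near the support of $\zeta$, so that $[\Op(b),\Op(\zeta)]=\Oh$. By Proposition \ref{revival} and the spectral theorem, the hypotheses of the lemma are satisfied with $\gamma-{\mathcal A}(b)/\hbar$ in place of $\gamma$, and with
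$$
\alpha=\frac{{\mathcal A}(\zeta)}{P\hbar},\qquad B={\mathcal O}(\hbar^{-1}),\qquad D=N^d,\qquad\delta=\Oh .
$$
With $\varepsilon=1/(2l\hbar)$, condition \eqref{smalldelta} holds for large $\nu$. Using \eqref{weight}, we find $\theta\in[0,\theta_0]$ and an eigenspace $E$ of $U_{b+\theta\zeta}$ such that
$$
\scal{v,\Op(\zeta)v}\geq w-\frac1{2l}-o(1)\qquad\mbox{for all unit }v\in E .
$$
Since $\zeta_i\geq\zeta$ for $i\leq l$, G{\aa}rding's inequality shows that \eqref{good} holds for all unit $v\in E$, once $\nu\geq l$ is large enough.

Fix such a $\nu$. The matrix $U_{b'}$ depends continuously on $b'\in X$. So if $b'$ is close to $b+\theta\zeta$, then $U_{b'}$ has a unit eigenvector close to $E$, and this eigenvector still satisfies \eqref{good}. Thus $b+\theta\zeta\in G_l$. As $\theta_0$ is arbitrary and $X_0$ is dense in $X$, the set $G_l$ is dense. \finpreuve

\section{Strong scars for analytic perturbations}

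We now turn to $\Ta^4$, whose points we write as $(q,p)$ with $q,p\in\Ta^2$. Let $\tilde A(q,p)=(A_0q,A_0^{-1}p)$, and let $V\in C^\infty(\Ta^2)$ be a real function of $q$ alone. For $\epsilon\in\Ra$ we consider the maps, of the type studied in \cite{Ke1,Ke2},
$$
\tilde\Phi_\epsilon(q,p)=\big(A_0q,\ A_0^{-1}p-\epsilon\nabla V(A_0q)\big),\qquad
\tilde U_\epsilon=e^{-i\epsilon\Op(V)/\hbar}M(\tilde A).
$$
On $\Hi_N=\ell^2((N^{-1}\Za/\Za)^2)$ we have $M(\tilde A)\psi(q)=\psi(A_0^{-1}q)$. Hence, for $t\geq1$,
\begin{equation}\label{power}
\tilde U_\epsilon^t\psi(q)=\exp\Big(-\frac{i\epsilon}\hbar\sum_{k=0}^{t-1}V(A_0^{-k}q)\Big)\,\psi(A_0^{-t}q).
\end{equation}

The map $\tilde\Phi_\epsilon$ is Anosov for every $\epsilon$. Indeed, its differential is block triangular, and rescaling the $p$ component of tangent vectors makes it uniformly close to $\tilde A$.

It is in general genuinely nonlinear. Take for instance $V=\sin2\pi q_1$ and $\epsilon\neq0$, and let $e_u,e_s$ be unit eigenvectors of $A_0$ for $\Lambda,\Lambda^{-1}$. At the fixed point $(a,0)$, the two diagonal blocks of the differential have the eigenvalue $\Lambda$, with eigenvectors $(e_u,0)$ and $(0,e_s)$. The matrix entry that couples them is $4\pi^2\epsilon\Lambda(e_u)_1(e_s)_1\neq0$. So the differential has a Jordan block. Since $\tilde A$ is diagonalizable, $\tilde\Phi_\epsilon$ is not $C^1$-conjugate to a linear map.

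\begin{theo}\label{analytic}
Let $\epsilon\in\Ra$.

i) If $V$ is odd, then $\tilde U_\epsilon^{4n}=I$ for $N=\frac12(\Lambda^n+\Lambda^{-n})$. For every periodic orbit $F$ of $\tilde\Phi_\epsilon$ there is a semiclassical measure with $\mu(F)\geq1/4$.

ii) If $V$ is any real trigonometric polynomial, some semiclassical measure of $\tilde U_\epsilon$ gives positive mass to a periodic orbit.
\end{theo}

Both statements follow from the next lemma, in which we drop the index $\epsilon$.

\begin{lemm}\label{average}
Let $F$ be a finite $\tilde\Phi$-invariant set and $\kappa\geq2$ an even integer. Consider a sequence of pairs $(n,N)$ with $n\to\infty$ and $C^{-1}\Lambda^n\leq N\leq C\Lambda^n$. Assume that $\Hi_N$ has a $\tilde U$-invariant subspace $E$ on which $\tilde U^{\kappa n}=I$. Assume that $E$ contains a unit vector $\psi$ which is a linear combination, with bounded coefficients, of the states $ST(x)\eta_\hbar$, $x\in F$. Then some semiclassical measure satisfies $\mu(F)\geq1/\kappa$.
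\end{lemm}

\noindent{\it Proof.} For $t\geq1$,
$$
\tilde\Phi^t(q,p)=\Big(A_0^tq,\ A_0^{-t}p-\epsilon\sum_{k=1}^tA_0^{k-t}\nabla V(A_0^kq)\Big),
$$
and there is a similar formula for $t<0$. Hence $|\partial^\gamma\tilde\Phi^t|\leq C_\gamma(1+|t|)\Lambda^{|t||\gamma|}$ for $|\gamma|\geq1$.

Let $0<\rho<\rho'<1/2$, and let $0\leq f\leq1$ be smooth and equal to $1$ on $F$. For $|t|\leq\rho n$, the symbols $u_t=(1-f)\circ\tilde\Phi^t$ satisfy $|\partial^\gamma u_t|\leq C_\gamma\hbar^{-\rho'|\gamma|}$. For symbols in this class, the Weyl calculus gives Egorov's theorem for one time step with an error ${\mathcal O}(\hbar^{2-3\rho'})$ in norm. It also gives $\|\Op(u_t)ST(x)\eta_\hbar\|=|u_t(x)|+o(1)$. There are at most $n$ steps, and $u_t=0$ on $F$. We conclude that
$$
\scal{\psi,\tilde U^{-t}\Op(f)\tilde U^t\psi}=1-o(1),\qquad\mbox{uniformly for }|t|\leq\rho n .
$$
For all other $t$, this quantity is at least $-o(1)$ by G{\aa}rding's inequality.

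Let $W$ be the compression to $E$ of the average of $\tilde U^{-t}\Op(f)\tilde U^t$ over $-\kappa n/2\leq t<\kappa n/2$. It is self-adjoint, it commutes with $\tilde U|_E$, and $\scal{\psi,W\psi}\geq2\rho/\kappa-o(1)$. Take a joint unit eigenvector $v$ of $W$ and $\tilde U|_E$, for the largest eigenvalue of $W$. Then
$$
\scal{v,\Op(f)v}=\scal{v,Wv}\geq2\rho/\kappa-o(1).
$$
We now let $f$ decrease to the indicator function of $F$ and $\rho$ increase to $1/2$. A diagonal argument, with G{\aa}rding's inequality, gives the result. \finpreuve

\noindent{\bf Proof of Theorem \ref{analytic}.} {\it i)} For this $N$ we have $A_0^{2n}\equiv-I \bmod N$. Since $V$ is odd, $V(A_0^{-k-2n}q)=-V(A_0^{-k}q)$ on the lattice. The sum in \eqref{power} therefore vanishes for $t=4n$, and $\tilde U_\epsilon^{4n}=I$. We apply Lemma \ref{average} with $E=\Hi_N$ and $\kappa=4$.

{\it ii)} We may assume that $V$ has mean zero. Let $r\equiv1 \bmod 5$ be a large prime. The characteristic polynomial of $A_0$ has discriminant $320=5\cdot8^2$, so $A_0$ has two distinct eigenvalues modulo $r$. Let $e$ be an eigenvector modulo $r$. If $k\cdot e\equiv0$, then $A_0k\cdot e\equiv0$ because $A_0$ is symmetric, and so $r$ divides $\det(k,A_0k)$. This integer is nonzero for $k\neq0$. Hence, for $r$ large, $k\cdot e\not\equiv0 \bmod r$ for every frequency $k$ of $V$. It follows that
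\begin{equation}\label{cancel}
\sum_{i=0}^{r-1}V(q+ie/r)=0\qquad\mbox{for all }q .
\end{equation}

The matrix $Y=A_0-A_0^{-1}$ is invertible modulo $r$. We have $A_0^n-A_0^{-n}=s_nY$, where $s_n=(\Lambda^n-\Lambda^{-n})/(\Lambda-\Lambda^{-1})$ is an integer. Let $n$ run through the multiples of the order of $A_0$ modulo $r$, and set $N=rs_n$. Let $E\subset\Hi_N$ be the space of functions supported on the points $q=j/N$ such that $j \bmod r$ is a nonzero multiple of $e$. This space is invariant under $\tilde U_\epsilon$. For such a point $q$ we have, modulo $\Za^2$,
$$
A_0^{2n}q=q+s_nYA_0^nq\equiv q+Yj/r .
$$
Here $Yj/r$ is a nonzero multiple of $e/r$, and it is fixed by $A_0^{2n}$. The orbit of $q$ under $A_0^{2n}$ is thus $\{q+ie/r:0\leq i<r\}$. By \eqref{power} and \eqref{cancel}, $\tilde U_\epsilon^{2rn}=I$ on $E$.

Let $x_0=(0,p_0)$ be a fixed point of $\tilde\Phi_\epsilon$; there is one because $I-A_0^{-1}$ is invertible. The set $F=x_0+\{0\}\times(r^{-1}\Za/\Za)^2$ is invariant. The restriction of $ST(x_0)\eta_\hbar$ to the points $j/N$ with $j\equiv e \bmod r$ belongs to $E$ and equals
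$$
r^{-2}\sum_{l\in(\Za/r\Za)^2}e^{-2\pi i\,l\cdot e/r}\,T(0,l/r)\,ST(x_0)\eta_\hbar .
$$
This is a combination of coherent states centered at the distinct points of $F$, and its norm tends to $1/r$. After normalization, Lemma \ref{average} applies with $\kappa=2r$. It gives $\mu(F)\geq1/(2r)$, and $F$ is a finite union of periodic orbits. \finpreuve

\appendix

\section{Hyperbolicity of the slowed down maps}\label{appanosov}

We prove Proposition \ref{anosov} using two classical results. The first is a form of the cone criterion \cite{Le}: a diffeomorphism $\Phi$ of a compact manifold is Anosov if there is a continuous nondegenerate quadratic form ${\mathcal Q}$ on the tangent bundle such that ${\mathcal Q}\circ D\Phi-{\mathcal Q}$ is positive definite. The second is the theorem of Franks and Manning \cite{Ma}: an Anosov diffeomorphism of a torus is topologically conjugate to the automorphism in its homotopy class.

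\medskip

\noindent{\bf Proof of Proposition \ref{anosov}.} Choose $r_1,r_2>0$ such that $\chi=1$ on $B(0,r_1)$ and $\mathrm{supp}\,\chi\subset B(0,r_2)$. Assume that $\Lambda^{\ell-4}r_1>r_2$. Let $\Phi^{(k)}=\phi_{g_k}\circ\dots\circ\phi_{g_1}\circ A$ and $\Phi^{(0)}=A$.

Let $k\geq1$ and $|y|<\Lambda^{-k\ell-2}r_1$. The points $x_*+A^ty$, $0\leq t\leq1$, stay in the ball of radius $\Lambda^{-k\ell}r_1$ about $x_*$. On this ball $g_1=\dots=g_k=-H_*/K$. Hence
\begin{equation}\label{linear}
\Phi^{(k)}(x_*+y)=x_*+A^{\tau_k}y .
\end{equation}
The image of the set of these points $x_*+y$ contains $B(x_*,\Lambda^{-k\ell-4}r_1)$. For $k<L$, this last ball contains the support of $g_{k+1}$.

By \eqref{kicks} and the homogeneity of $H$, the map $\phi_{g_k}$ is conjugate, by a dilation, to the flow of $\chi H$ at time $-1/K$. So $\|D\phi_{g_k}-I\|\leq C/K$, where $C$ depends only on $d$ and $m$.

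Now fix $x$ and $0\leq k<L$. If $\Phi^{(k)}(x)\notin\mathrm{supp}\,g_{k+1}$, then $D\Phi^{(k+1)}(x)=D\Phi^{(k)}(x)$. Otherwise $D\Phi^{(k)}(x)=A^{\tau_k}$ by \eqref{linear}, and $D\Phi^{(k+1)}(x)=D\phi_{g_{k+1}}A^{\tau_k}$. By induction on $k$, we have at every point
$$
D\Phi^{(L)}(x)=E\,A^\tau,\qquad\mbox{with }\ \|E-I\|\leq C/K\ \mbox{ and }\ 1/m\leq\tau\leq1 .
$$

Let ${\mathcal Q}(v)=|v^u|^2-|v^s|^2$, where $v=v^u+v^s$ is the orthogonal decomposition into the unstable and stable spaces of $A$. For $\tau\geq1/m$ we have ${\mathcal Q}(A^\tau v)-{\mathcal Q}(v)\geq(1-\Lambda^{-2/m})|v|^2$. If $K\geq C$, we also have $|{\mathcal Q}(Ev')-{\mathcal Q}(v')|\leq3CK^{-1}|v'|^2$ for all $v'$. As $|A^\tau v|\leq\Lambda^2|v|$, we get
$$
{\mathcal Q}(D\Phi^{(L)}v)-{\mathcal Q}(v)\geq\big(1-\Lambda^{-2/m}-3C\Lambda^4K^{-1}\big)|v|^2 .
$$
This form is positive definite for large $K$, and it remains so when $\Phi^{(L)}$ is replaced by $\Phi_b$ with $b$ small. So $\Phi_b$ is Anosov. It is homotopic to $A$, and hence topologically conjugate to it. Finally, $db$ vanishes to infinite order at $x_*$ for every $b\in X$. Together with \eqref{linear} for $k=L$, this gives $\Phi_b(x_*)=x_*$ and $D\Phi_b(x_*)=A^{1/m}$. \finpreuve

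\begin{thebibliography}{99}

\bibitem{An} N. Anantharaman, {\it Entropy and the localization of eigenfunctions}, Ann. of Math. 168 (2008), 435--475.

\bibitem{AN} N. Anantharaman, S. Nonnenmacher, {\it Half-delocalization of eigenfunctions for the Laplacian on an Anosov manifold}, Ann. Inst. Fourier 57 (2007), 2465--2523.

\bibitem{BonDB} F. Bonechi, S. De Bi\`evre, {\it Controlling strong scarring for quantized ergodic toral automorphisms}, Duke Math. J. 117 (2003), 571--587.

\bibitem{BDB} J.-M. Bouclet, S. De Bi\`evre, {\it Long time propagation and control on scarring for perturbed quantized hyperbolic toral automorphisms}, Ann. Henri Poincar\'e 6 (2005); arXiv:math-ph/0409069.

\bibitem{BoDB} A. Bouzouina, S. De Bi\`evre, {\it Equipartition of the eigenfunctions of quantized ergodic maps on the torus}, Comm. Math. Phys. 178 (1996), 83--105.

\bibitem{DyJe} S. Dyatlov, M. J\'ez\'equel, {\it Semiclassical measures for higher dimensional quantum cat maps}, arXiv:2108.10463.

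\bibitem{DJN} S. Dyatlov, L. Jin, S. Nonnenmacher, {\it Control of eigenfunctions on surfaces of variable curvature}, J. Amer. Math. Soc. 35 (2022), 361--465.

\bibitem{EN} S. Eswarathasan, S. Nonnenmacher, {\it Strong scarring of logarithmic quasimodes}, arXiv:1507.08371.

\bibitem{FN} F. Faure, S. Nonnenmacher, {\it On the maximal scarring for quantum cat map eigenstates}, Comm. Math. Phys. 245 (2004), 201--214.

\bibitem{FNDB} F. Faure, S. Nonnenmacher, S. De Bi\`evre, {\it Scarred eigenstates for quantum cat maps of minimal periods}, Comm. Math. Phys. 239 (2003), 449--492.

\bibitem{Gu} B. Gutkin, {\it Entropic bounds on semiclassical measures for quantized one-dimensional maps}, arXiv:0802.3400.

\bibitem{Ha} A. Hassell, {\it Ergodic billiards that are not quantum unique ergodic}, Ann. of Math. 171 (2010), 605--619.

\bibitem{Ka} T. Kato, {\it Perturbation theory for linear operators}, Springer, 1966.

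\bibitem{Kat} A. Katok, {\it Bernoulli diffeomorphisms on surfaces}, Ann. of Math. 110 (1979), 529--547.

\bibitem{Ke1} D. Kelmer, {\it Scarring on invariant manifolds for perturbed quantized hyperbolic toral automorphisms}, Comm. Math. Phys. 276 (2007), 381--395.

\bibitem{Ke2} D. Kelmer, {\it Scarring for quantum maps with simple spectrum}, Compositio Math. 147 (2011), 1608--1612.

\bibitem{Le} J. Lewowicz, {\it Lyapunov functions and topological stability}, J. Differential Equations 38 (1980), 192--209.

\bibitem{Ma} A. Manning, {\it There are no new Anosov diffeomorphisms on tori}, Amer. J. Math. 96 (1974), 422--429.

\bibitem{No} S. Nonnenmacher, {\it Entropy of chaotic eigenstates}, arXiv:1004.4964.

\bibitem{Ri} G. Rivi\`ere, {\it Entropy of semiclassical measures in dimension 2}, Duke Math. J. 155 (2010), 271--335.

\bibitem{RS} Z. Rudnick, P. Sarnak, {\it The behaviour of eigenstates of arithmetic hyperbolic manifolds}, Comm. Math. Phys. 161 (1994), 195--213.

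\bibitem{Sch} N. Schwartz, {\it The full delocalization of eigenstates for the quantized cat map}, arXiv:2103.06633.

\bibitem{Zw} M. Zworski, {\it Semiclassical analysis}, Graduate Studies in Mathematics 138, Amer. Math. Soc., 2012.

\end{thebibliography}

\end{document}
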